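\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\FRAC}{\mathrm{FRAC}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\fr}{\mathrm{frac}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The Approximation Threshold of Polytope Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In polytope scheduling, jobs are processed preemptively at rates that must satisfy a given system of packing constraints. The model includes unrelated machines, bandwidth sharing in networks, and multi-resource cluster scheduling. For the offline problem of minimizing total weighted completion time, a $(2+\eps)$-approximation is known, while the known hardness is the APX-hardness inherited from unrelated machines. We close this gap: it is NP-hard to approximate the problem within $2-\eps$, even for jobs of unit size and weight and a $0/1$ constraint matrix.

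We then determine the threshold for every objective $\sum_j w_j f(C_j)$ in which the growth of $f$ lies between two positive powers. It equals the integrality gap of the fractional relaxation, which charges each piece of a job at the time it is processed. In one direction, we turn any gap instance into an NP-hardness result with the same factor, using the balanced hypergraph colorings of Guruswami and Lee. In the other, we give a single rounding algorithm that attains the gap for every such $f$. For $f(t)=t^\gamma$ the threshold is $\gamma+1$. None of our results relies on the Unique Games Conjecture.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A job in a computing cluster or a network usually holds several resources at once. A transfer occupies every link of its path, and a computation occupies processors, memory, and bandwidth in fixed proportions. The scheduler may divide the resources among the jobs and revise the division at any time. Because this decision is continuous, one may hope that good schedules can be found by linear programming.

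An example shows what a linear program misses. Suppose that a hundred transfers of one second each share a link. If they are sent one after another, the average transfer ends after about fifty seconds. If they share the link equally, each of them ends after a hundred seconds. The average \emph{bit} arrives at the same time in both schedules, so a relaxation that charges for bits cannot tell them apart. On one link, the remedy is to let the jobs take turns. In a network, taking turns without wasting capacity requires splitting the jobs into groups that each load all the links evenly. How much of the factor of two can an efficient algorithm recover when such groups exist?

We show that in the worst case it recovers nothing, and that the same holds for a broad family of objectives.

\subsection{Polytope Scheduling Model}
We use the model of Im, Kulkarni, and Munagala~\cite{IKM}. An instance $I$ has $n$ jobs and $D$ resources. Job $j$ has a size $p_j>0$, a weight $w_j>0$, a release date $r_j\ge 0$, and a column in a nonnegative $D\times n$ matrix $B$ with no zero column. All data are rational and given explicitly. The \emph{rate polytope} is
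$$\calP=\{y\in\mathbb{R}^n_{\ge0} \mid By\le \mathbf{1}\}.$$
A \emph{schedule} is a measurable map $y:[0,\infty)\to\calP$ with $y_j(t)=0$ for $t<r_j$, under which every job eventually receives $p_j$ units of processing. For $\alpha\in[0,1]$, the \emph{$\alpha$-point} of job $j$ is
$$t_j(\alpha)=\min\Big\{t\ge0 \ \Big|\ \int_0^t y_j(s)\,ds\ge \alpha p_j\Big\},$$
and its completion time is $C_j=t_j(1)$. We allow rates to stay positive after completion.

Given a cost function $f$, we minimize $\cost(y)=\sum_j w_jf(C_j)$, and write $\OPT(I)$ for the infimum. The standard objective, total weighted completion time, is $f(t)=t$. Higher powers are used to penalize uneven completion times.

\subsection{Prior Work: Approximation and Hardness}
For $f(t)=t$, there is a $(2+\eps)$-approximation for every polytope~\cite{JLM,LLM}. It solves a linear program and slows down its solution by a random factor. The recent account in~\cite{JLZ} lists this as the best known offline guarantee. On the negative side, the problem contains preemptive scheduling on unrelated machines, which is APX-hard but has a $1.698$-approximation~\cite{Sitters}. That special case therefore cannot explain the factor of two. As far as we know, no stronger hardness has been stated for general polytopes, which leaves the following question.

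\begin{quote}
\emph{Can total weighted completion time be approximated within a factor smaller than $2$ on every packing polytope?}
\end{quote}

\subsection{Summary of Contributions}
\begin{itemize}
\item We answer this question in the negative, unless $\mathrm{P}=\mathrm{NP}$.
\item For a broad family of cost functions, we prove matching upper and lower bounds on the best ratio attainable in polynomial time. Both equal the gap of one relaxation.
\end{itemize}

\subsection{Fractional Cost and Integrality Gap}
We first specify the cost functions.

\begin{definition}
\label{def:regular}
A function $f:[0,\infty)\to[0,\infty)$ with $f(0)=0$ and $f(1)>0$ is \textbf{regular} if there are constants $0<a\le b$ such that
$$\lambda^a f(t)\le f(\lambda t)\le \lambda^b f(t)\qquad\text{for all } t\ge0 \text{ and } \lambda\ge1.$$
\end{definition}

Regular functions are continuous and increasing. They include all positive powers and are closed under sums, products, maxima, and minima. Throughout, $f$ is a fixed regular function with exponents $a$ and $b$. We assume that it can be evaluated at rational points in polynomial time. Evaluation within a factor $1+\eps$ is enough, since this changes the guarantee of our algorithm only by a constant number of such factors.

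\begin{definition}
\label{def:gap}
The \textbf{fractional cost} of a schedule $y$ is
$$\fr(y)=\sum_j w_j\int_0^1 f(t_j(\alpha))\,d\alpha,$$
and $\FRAC(I)$ is its infimum over all schedules for $I$. The \textbf{integrality gap} of $f$ is $\rho(f)=\sup_I \OPT(I)/\FRAC(I)$.
\end{definition}

For $f(t)=t$, the fractional cost is the weighted mean busy time~\cite{Goemans}.

\subsection{Our Results}
Our first result (Section~\ref{sec:unit}) holds already for very simple instances.

\begin{theorem}
\label{thm:unit}
For all constants $\gamma,\eps>0$, it is NP-hard to approximate $\sum_j C_j^\gamma$ within $\gamma+1-\eps$. This holds even if all sizes and weights are $1$, all release dates are $0$, and $B$ is a $0/1$ matrix with a bounded number of ones in each row. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no such approximation exists even if the number of ones in each column is bounded as well.
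\end{theorem}

The bounds on rows and columns depend only on $\gamma$ and $\eps$. For $\gamma=1$, the theorem shows that the factor $2$ of~\cite{JLM,LLM} is optimal.

In Section~\ref{sec:reduction}, we show that \emph{every} gap instance yields a hardness result.

\begin{theorem}
\label{thm:hard}
For every regular $f$ and constant $\eps>0$, it is NP-hard to approximate $\sum_j w_jf(C_j)$ within $\rho(f)-\eps$.
\end{theorem}

In Section~\ref{sec:rounding}, we give the matching algorithm. It does not need to know the value of $\rho(f)$.

\begin{theorem}
\label{thm:alg}
For every regular $f$ and constant $\eps>0$, there is a deterministic polynomial time $(\rho(f)+\eps)$-approximation for $\sum_j w_jf(C_j)$, with arbitrary release dates.
\end{theorem}

Lemma~\ref{lem:gap} below shows that $\rho(t^\gamma)=\gamma+1$. Hence the threshold for the $\ell_\gamma$-norm of completion times is $(\gamma+1)^{1/\gamma}$. For instance, it is $\sqrt3$ for the Euclidean norm.

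\subsection{Related Work}
\paragraph{Polytope Scheduling.} Much of the literature concerns online algorithms that do not know the job sizes, especially Proportional Fairness~\cite{IKM,JLM,JLZ}. Its lower bounds come from missing information, and say nothing about an offline algorithm. Lindermayr, Liu, and Megow~\cite{LLM} study a generalization in which one pays for the completion times of groups of jobs. Our hardness results do not use groups.

\paragraph{Concurrent Open Shop.} The closest earlier hardness results are for concurrent open shop. Bansal and Khot~\cite{BK} proved hardness within $2-\eps$ under the Unique Games Conjecture, and Sachdeva and Saket~\cite{SS} removed the conjecture. The instance in Section~\ref{sec:unit}, with a job for each vertex of a hypergraph and a machine for each edge, is the one used by Bansal and Khot. Their hypergraphs would also give the factor $2-\eps$ for our problem under the same conjecture.

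The two scheduling models differ in that an open shop job may use its machines at different times, while our jobs hold all their resources simultaneously. We therefore need each color class, on its own, to load every resource almost evenly. This is what the theorem of Guruswami and Lee~\cite{GL} provides, and given that theorem, the proof of Theorem~\ref{thm:unit} is short.

\paragraph{Gaps, Hardness, and Rounding.} Under the Unique Games Conjecture, integrality gaps determine the approximability of constraint satisfaction problems~\cite{Rag} and of their strict monotone variants~\cite{KMTV}. Theorems~\ref{thm:hard} and~\ref{thm:alg} are statements of the same kind that assume only $\mathrm{P}\ne\mathrm{NP}$. Our algorithm adapts the idea of Raghavendra and Steurer~\cite{RS} of merging variables with similar fractional values and solving the small instance that remains. We combine it with geometric time slots and time stretching, as in~\cite{Afrati}, and with the shifting technique of~\cite{HM}.

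\section{Prelude: Slowing Down and Taking Turns}
\label{sec:prelude}

\subsection{Bounds on the Gap}
The following example contains the whole gap for power functions.

\begin{example}
\label{eg:single}
\normalfont
Consider one job of size $T$ and weight $1$, released at time $0$, with the constraint $y\le1$. Then $\OPT=f(T)$ and $\FRAC=\int_0^1 f(\alpha T)\,d\alpha$. If the job could be cut into $k$ equal parts that are paid for separately, their average cost would approach $\FRAC$ as $k$ grows. Our reductions build instances in which it is hard to decide whether such a cut is available.
\end{example}

The upper bound in the next lemma is the slow-motion argument of Schulz and Skutella~\cite{SchSk} and Queyranne and Sviridenko~\cite{QS}, with the distribution adjusted to the exponent.

\begin{lemma}
\label{lem:gap}
We have $a+1\le\rho(f)\le b+1$. In particular, $\rho(t^\gamma)=\gamma+1$.
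\end{lemma}
\begin{proof}
In Example~\ref{eg:single}, $f(\alpha T)\le\alpha^af(T)$, so $\FRAC\le \OPT/(a+1)$.

For the upper bound, fix a schedule $y$ and $\alpha\in(0,1]$. The map $t\mapsto y(\alpha t)$ is a schedule, and it completes job $j$ at time $t_j(\alpha)/\alpha$. Draw $\alpha$ with density $(b+1)\alpha^b$. Since $f(t/\alpha)\le\alpha^{-b}f(t)$, the expected cost is at most
$$\sum_j w_j\int_0^1(b+1)\alpha^b\cdot\alpha^{-b}f(t_j(\alpha))\,d\alpha=(b+1)\,\fr(y).\qedhere$$
\end{proof}

\subsection{Balanced Colorings}
We use the following result as a black box. A hypergraph is $r$-uniform if each edge has exactly $r$ vertices.

\begin{theorem}[Guruswami and Lee~\cite{GL}]
\label{thm:GL}
For all integers $Q,k\ge2$ and every $\delta>0$, there is an $\eta>0$ such that, given a $Qk$-uniform hypergraph $H=(V,E)$, it is NP-hard to distinguish between the following cases.
\begin{itemize}
\item \textbf{Yes:} There is a coloring of $V$ with $k$ colors in which every edge has at least $Q-1$ vertices of every color.
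\item \textbf{No:} Every set of at least $\delta|V|$ vertices contains at least an $\eta$ fraction of the edges, and in particular contains an edge.
\end{itemize}
\end{theorem}

Write $N=|V|$. In the Yes case, every edge has at most
\begin{equation}
\label{eq:balanced}
Qk-(k-1)(Q-1)<Q+k
\end{equation}
vertices of any one color. The color classes need not have equal sizes, so we will process them in a uniformly random cyclic order. Each vertex then has a uniformly random \emph{position} in $\{1,\ldots,k\}$.

We will also use the fact that for a nonnegative nondecreasing function $g$ on $[0,1]$,
\begin{equation}
\label{eq:riemann}
\frac1k\sum_{i=1}^k g(i/k)\le\int_0^1g(\alpha)\,d\alpha+\frac{g(1)}{k}.
\end{equation}

\section{Unit Jobs}
\label{sec:unit}
We now prove Theorem~\ref{thm:unit}.

\subsection{Reduction}
Let $H=(V,E)$ be as in Theorem~\ref{thm:GL}. Create a job of unit size and weight for each $v\in V$, released at time $0$. The constraints are
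$$\sum_{v\in e}y_v\le1\quad\forall e\in E,\qquad\qquad y_v\le1\quad\forall v\in V.$$
Each row has at most $Qk$ ones.

\subsection{Analysis}
\paragraph{Yes Case.} Process the color classes one after another, each for $Q+k$ units of time. Every job in the current class runs at rate $1/(Q+k)$, which is feasible by Equation~\eqref{eq:balanced}. A job in position $i$ completes at time $i(Q+k)$. Averaging over the cyclic orders and applying Equation~\eqref{eq:riemann} to $g(\alpha)=\alpha^\gamma$ gives
\begin{equation}
\label{eq:unit-yes}
\OPT\le N\,\big(k(Q+k)\big)^\gamma\left(\frac1{\gamma+1}+\frac1k\right).
\end{equation}

\paragraph{No Case.} Fix any schedule. The jobs of an edge need $Qk$ units of processing, and receive at most one unit per unit of time. Thus the jobs that complete before time $Qk$ contain no edge, and there are fewer than $\delta N$ of them. Therefore
\begin{equation}
\label{eq:unit-no}
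\OPT\ge(1-\delta)\,N\,(Qk)^\gamma.
\end{equation}

The ratio between the bounds in Equations~\eqref{eq:unit-no} and~\eqref{eq:unit-yes} is
$$(1-\delta)\left(1+\frac kQ\right)^{-\gamma}\left(\frac1{\gamma+1}+\frac1k\right)^{-1}.$$
It exceeds $\gamma+1-\eps$ if we choose $k$ large, then $Q$ large, and $\delta$ small. This proves the first part of the theorem.

\paragraph{Bounded Columns.} We sparsify $H$ by sampling, as in~\cite{Trevisan}. Assume $\delta\le1/2$. Sample $m=\lceil2N/\eta\rceil\le3N/\eta$ edges independently and uniformly. Delete every vertex that lies in more than $\Delta=3Qk/(\eta\delta)$ of the samples, along with all samples containing it. The degrees sum to $mQk\le\delta N\Delta$, so the set $V'$ of remaining vertices has size $N'\ge(1-\delta)N$. Apply the reduction to the remaining hypergraph. Each column has at most $\Delta+1$ ones.

In the Yes case, the coloring remains valid, so Equation~\eqref{eq:unit-yes} holds with $N'$ in place of $N$. In the No case, a fixed set of at least $\delta N$ vertices contains no sample with probability at most $(1-\eta)^m\le e^{-2N}$. By the union bound, with probability at least $1-(2/e^2)^N$, every such set contains a sample. A sample contained in $V'$ is never deleted. So fewer than $\delta N\le2\delta N'$ jobs complete before time $Qk$, and $\OPT\ge(1-2\delta)N'(Qk)^\gamma$. The parameters can be chosen as before, which completes the proof of Theorem~\ref{thm:unit}.

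\section{From Gap Instances to Hardness}
\label{sec:reduction}

\subsection{Result and Proof Idea}
The previous section replaced the single job of Example~\ref{eg:single} by the vertices of a hypergraph. We now make this replacement for all jobs of an arbitrary instance at once. The load of a job on a resource becomes the average load of its copies in an edge, and we impose the constraint for every choice of one edge per job. Since the original instance is fixed, there are only polynomially many choices.

If the hypergraph has a balanced coloring, the copies of each job take turns, and together they pay its fractional cost. Otherwise, the first few copies to finish already contain an edge, and averaging over these edges gives a schedule for the original instance.

\begin{lemma}
\label{lem:reduction}
Fix an instance $I$ and $\xi\in(0,1)$. For suitable constants $Q,k,\delta$, a hypergraph $H$ as in Theorem~\ref{thm:GL} can be mapped in polynomial time to an instance $I_H$ such that:
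\begin{enumerate}
\item in the Yes case, $\OPT(I_H)\le N\,(\FRAC(I)+2\xi)$;
\item in the No case, $\OPT(I_H)\ge N\,\frac{1-\xi}{1+\xi}\,\OPT(I)$.
\end{enumerate}
\end{lemma}

Theorem~\ref{thm:hard} follows by choosing $I$ with $\OPT(I)/\FRAC(I)>\rho(f)-\eps/2$, and then $\xi$ sufficiently small.

\subsection{Reduction}
Fix a schedule $y$ for $I$ with $\fr(y)\le\FRAC(I)+\xi$, and let $t_j(\alpha)$ denote its $\alpha$-points. Choose $k\ge2$ with $\cost(y)/k\le\xi$. Choose $Q\ge2$ such that $s=1+k/Q$ satisfies $s^b\le1+\xi$, and let $\delta=\xi$.

For each job $j$ of $I$ and each $v\in V$, the instance $I_H$ has a \emph{copy} $(j,v)$ with size $p_j$, weight $w_j$, and release date $r_j$. We denote its rate by $x_{jv}$. The constraints are
\begin{align}
\sum_{j=1}^nB_{dj}\sum_{v\in e_j}x_{jv}&\le k(Q+k) &&\forall d\in[D],\ (e_1,\ldots,e_n)\in E^n,\label{eq:main-rows}\\
B_{dj}\,x_{jv}&\le k &&\forall d\in[D],\ j\in[n],\ v\in V.\label{eq:cap-rows}
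\end{align}
Dividing by the right-hand sides puts them in standard form. The second family only ensures that no column is zero. There are $D|E|^n+DnN$ constraints, and $D$ and $n$ are constants.

\subsection{Analysis}
\paragraph{Yes Case.} Assign positions to the vertices by a random cyclic order of the colors. If $v$ has position $i$, set
$$x_{jv}(t)=\begin{cases}k\,y_j(t)&\text{if } t_j\!\left(\frac{i-1}{k}\right)<t\le t_j\!\left(\frac ik\right),\\[2pt] 0&\text{otherwise.}\end{cases}$$
Job $j$ receives $p_j/k$ units of processing from $y$ in this interval. Hence $(j,v)$ receives $p_j$ units and completes by time $t_j(i/k)$. Release dates are respected because $y$ respects them.

At any time, the running copies of job $j$ all have the same color. By Equation~\eqref{eq:balanced}, every edge $e$ thus satisfies $\sum_{v\in e}x_{jv}(t)\le k(Q+k)\,y_j(t)$. Together with $By(t)\le\mathbf 1$, this gives Constraint~\eqref{eq:main-rows}. Constraint~\eqref{eq:cap-rows} follows from $x_{jv}(t)\le k\,y_j(t)$.

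Each position is uniform, so by Equation~\eqref{eq:riemann} the expected cost is at most
$$N\sum_jw_j\cdot\frac1k\sum_{i=1}^kf\big(t_j(i/k)\big)\le N\left(\fr(y)+\frac{\cost(y)}k\right)\le N\,(\FRAC(I)+2\xi).$$

\paragraph{No Case.} Let $x$ be any schedule for $I_H$. For each $j$, let $\tau_j$ be the $\lceil\delta N\rceil$-th smallest completion time among the copies of $j$. More than $(1-\delta)N$ of these copies complete at time $\tau_j$ or later, so
\begin{equation}
\label{eq:late}
\cost(x)\ge(1-\delta)\,N\sum_jw_jf(\tau_j).
\end{equation}
At least $\delta N$ copies of $j$ complete by time $\tau_j$, so their vertices contain an edge $e_j$. Define
$$\bar y_j(t)=\frac1{Qk}\sum_{v\in e_j}x_{jv}(t).$$
Then $\bar y_j$ vanishes before $r_j$, and $\int_0^{\tau_j}\bar y_j(t)\,dt\ge p_j$. Constraint~\eqref{eq:main-rows} for the tuple $(e_1,\ldots,e_n)$ gives $B\bar y(t)\le s\cdot\mathbf1$ at all times. It follows that $t\mapsto\bar y(t/s)/s$ is a schedule for $I$ that completes each job $j$ by time $s\tau_j$. Therefore
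$$\OPT(I)\le s^b\sum_jw_jf(\tau_j)\le(1+\xi)\sum_jw_jf(\tau_j).$$
Combining this with Equation~\eqref{eq:late} proves Lemma~\ref{lem:reduction}, and hence Theorem~\ref{thm:hard}.

\section{Rounding to the Integrality Gap}
\label{sec:rounding}

\subsection{Result and Proof Idea}
We now prove Theorem~\ref{thm:alg}. For $f(t)=t^\gamma$, slow motion already attains the gap. For other functions, Lemma~\ref{lem:gap} determines $\rho(f)$ only up to an interval, so we use the definition of the gap directly.

We merge jobs that are processed in nearly the same way by an optimal fractional solution. The result is again a polytope scheduling instance, and its fractional cost is hardly larger than before. By Definition~\ref{def:gap}, it has a schedule within a factor $\rho(f)$ of that cost. If it has a constant number of jobs, we can find such a schedule by enumeration.

The difficulty is that the fractional solution may span many time scales, which would create too many kinds of jobs. We therefore cut the scales into blocks and treat each block separately. Most jobs are far above the lower end of their block, and for them the delay caused by all earlier blocks is negligible.

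Fix a rational $\eps\in(0,1/4]$. We will obtain the ratio $\rho(f)+O(\eps)$, where the hidden constant depends only on $b$. Set
$$\theta=1+\eps,\qquad\sigma=\frac1{1-2\eps},\qquad\kappa=\frac{12}{\eps^2},$$
and choose an integer $L$ with
\begin{equation}
\label{eq:L}
\theta^L\ge2\qquad\text{and}\qquad L\ge\frac{\kappa^b}{\eps^2(\theta^a-1)}.
\end{equation}

\subsection{Time Slots and Two Subroutines}
Job $j$ needs time $\pi_j=p_j\max_dB_{dj}$ when it runs alone. Running the jobs one by one after the last release date completes them all by $T=\max_jr_j+\sum_j\pi_j$. With $W=\sum_jw_j$, this gives $\OPT\le Wf(T)$. By regularity, every schedule of cost at most $2\,\OPT$ satisfies
$$\pi_j\le C_j\le T^*:=T\cdot\big(2W/\min_iw_i\big)^{1/a}\qquad\text{for all } j.$$

Let $u_0$ be the smallest among the values $\pi_j$ and the positive release dates. Define $u_h=u_0\theta^h$ for every integer $h$. \emph{Slot} $0$ is the interval $[0,u_0]$, and slot $h\ge1$ is $(u_{h-1},u_h]$. Let $\ell_h$ be the length of slot $h$, and choose a polynomially bounded $h_{\max}$ with $u_{h_{\max}}\ge\theta T^*$.

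In the following linear program, $x_{jh}$ is the fraction of job $j$ processed in slot $h\in\{0,\ldots,h_{\max}\}$.
\begin{equation}
\label{eq:LP}
\text{Minimize}\ \ \sum_j w_j\sum_h x_{jh}\,f(u_h)
\end{equation}
\[\begin{array}{rcll}
\sum_hx_{jh}&=&1&\forall j\\
\sum_jB_{dj}\,p_j\,x_{jh}&\le&\ell_h&\forall d,h\\
x_{jh}&=&0&\text{if slot $h$ starts before } r_j\\
x_{jh}&\ge&0&\forall j,h
\end{array}\]

\begin{lemma}
\label{lem:LP}
The optimal value $Z$ of Program~\eqref{eq:LP} satisfies $Z\le\theta^{2b}\,\OPT$.
\end{lemma}
\begin{proof}
Take a schedule $y$ of cost at most $2\,\OPT$, with rates set to zero after completion. The stretched schedule $t\mapsto y(t/\theta)/\theta$ completes job $j$ at time $\theta C_j\le u_{h_{\max}}$. Let $x_{jh}$ be the fraction of $j$ that it processes in slot $h$. The first two families of constraints hold.

Suppose $x_{jh}>0$. Then $r_j\le u_h/\theta$. For $h\ge1$, this is the start of the slot. For $h=0$, it forces $r_j=0$ by the choice of $u_0$. So $x$ is feasible. Moreover, $u_h\le\theta^2C_j$, because $u_{h-1}<\theta C_j$ when $h\ge1$, and $u_0\le C_j$. Hence $Z\le\theta^{2b}\cost(y)$. Taking the infimum over $y$ gives the claim.
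\end{proof}

\begin{lemma}
\label{lem:few}
For instances with a constant number of jobs, a schedule of cost at most $\theta^b\,\OPT$ can be computed in polynomial time.
\end{lemma}
\begin{proof}
Enumerate all assignments of a deadline in $\{u_0,\ldots,u_{h_{\max}}\}$ to each job. There are polynomially many. The release dates and deadlines divide time into intervals, and since $\calP$ is convex, we may assume that rates are constant on each interval. Whether the deadlines can be met is thus a linear feasibility problem. Among the feasible assignments, choose one that minimizes the weighted sum of $f$ at the deadlines.

Rounding up the completion times of any schedule of cost at most $2\,\OPT$ gives a feasible assignment, and increases its cost by a factor of at most $\theta^b$.
\end{proof}

\subsection{Algorithm}
Solve Program~\eqref{eq:LP}, and let $x$ be an optimal solution. Set $x_{jh}=0$ for $h>h_{\max}$. For each job, define
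$$h_j=\min\Big\{h\ \Big|\ \sum_{h'\le h}x_{jh'}\ge1-\eps\Big\}.$$
For each \emph{offset} $o\in\{0,\ldots,L-1\}$, we construct one schedule, and we output the cheapest of the $L$ schedules. Given $o$, the \emph{blocks} are the sets
$$J_i=\{j\mid i-L<h_j\le i\},\qquad i\equiv o\pmod L.$$
Each nonempty block $J_i$ is handled as follows.

\begin{enumerate}
\item \textbf{Cells.} Divide $[0,u_i]$ into at most $L+1$ \emph{cells}. If $i\ge L$, the first cell is the union $[0,u_{i-L}]$ of slots $0,\ldots,i-L$, and the other cells are the slots $i-L+1,\ldots,i$. If $i<L$, the cells are the slots $0,\ldots,i$. Let $x_{jc}$ be the sum of $x_{jh}$ over the slots $h$ in cell $c$.

\item \textbf{Types.} For $j\in J_i$, round each $x_{jc}$ down to a multiple of $\eps/(L+1)$. The resulting vector $z=(z_c)$ is the \emph{type} of $j$. Its total $|z|=\sum_cz_c$ is at least $1-2\eps$.

\item \textbf{Merging.} Build an instance $I_i$ with one job for each type $z$ that occurs. This job has size $|z|$ and is released at the start of the first cell with $z_c>0$. Its weight and column are
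$$w_z=\sum_{j\in J_i\text{ of type }z}w_j,\qquad\qquad B'_{dz}=\sum_{j\in J_i\text{ of type }z}B_{dj}\,p_j.$$
The \emph{reference schedule} for $I_i$ runs job $z$ at rate $z_c/\mathrm{length}(c)$ during each cell $c$.

\item \textbf{Solving.} Compute a schedule for $I_i$ by Lemma~\ref{lem:few}. Follow it until time $u_i/\eps$, and then run the reference schedule once from its beginning. Call the result $\hat y$, and its completion times $\hat C_z$.

\item \textbf{Placing.} Let $s_i=6u_{i-L}/\eps$. During $[s_i,\ s_i+\sigma\theta u_i/\eps]$, run each job $j\in J_i$ of type $z$ at rate
$$y_j(t)=p_j\,\hat y_z\!\left(\frac{t-s_i}{\sigma}\right).$$
\end{enumerate}

There are at most $((L+1)/\eps+1)^{L+1}$ types, which is a constant. So Lemma~\ref{lem:few} applies in Step 4, and the algorithm runs in polynomial time.

\subsection{Analysis}
Write $Z_j=w_j\sum_hx_{jh}f(u_h)$, so that $Z=\sum_jZ_j$. More than an $\eps$ fraction of job $j$ lies in slots $h\ge h_j$. Hence
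\begin{equation}
\label{eq:tail}
w_jf(u_{h_j})\le Z_j/\eps.
\end{equation}
For a fixed offset and $j\in J_i$, define the \emph{overhead} of job $j$ as $R_j=w_jf(\kappa\,u_{i-L})$, and let $R=\sum_jR_j$. It will pay both for merging the early slots and for waiting for the earlier blocks.

\subsubsection{Feasibility}
\begin{lemma}
\label{lem:feasible}
For every offset, the algorithm constructs a schedule. A job $j\in J_i$ of type $z$ completes by time $s_i+\sigma\hat C_z$.
\end{lemma}
\begin{proof}
Summing the constraints of Program~\eqref{eq:LP} over the slots in a cell $c$ gives
$$\sum_zB'_{dz}\,z_c\le\sum_{j\in J_i}B_{dj}\,p_j\,x_{jc}\le\mathrm{length}(c).$$
Thus the reference schedule is feasible for $I_i$, and it completes every job by time $u_i$. Consequently, $\hat y$ is feasible and $\hat C_z\le u_i/\eps+u_i=\theta u_i/\eps$.

The intervals used by different blocks do not overlap. Indeed, $\sigma\theta\le3$ and $u_{i-L}\le u_i/2$, so the interval of block $J_i$ ends by
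$$\frac{6u_{i-L}}\eps+\frac{3u_i}\eps\le\frac{6u_i}\eps=s_{i+L}.$$
Within this interval, the load on resource $d$ is $\sum_jB_{dj}y_j=\sum_zB'_{dz}\hat y_z\le1$. By time $s_i+\sigma\hat C_z$, job $j$ has received $p_j\,\sigma|z|\ge p_j$ units of processing.

Finally, consider the release date of $j$, and let $c$ be the first cell with $z_c>0$. Then $x_{jc}>0$. If $c$ is the merged cell $[0,u_{i-L}]$, then $r_j\le u_{i-L}\le s_i$. Otherwise $c$ is a single slot, and $r_j$ is at most its start, which is the release date of $z$ in $I_i$. Step 5 only delays processing, so in both cases $j$ does not run before $r_j$.
\end{proof}

\subsubsection{Cost of a Block}
\begin{lemma}
\label{lem:block}
For every offset and every block,
$$\sum_{j\in J_i}w_jf(C_j)\le\theta^{3b}\sigma^{b+1}\rho(f)\sum_{j\in J_i}(Z_j+R_j)+\sum_{j\in J_i}R_j.$$
\end{lemma}
\begin{proof}
The reference schedule processes a fraction $z_c/|z|$ of job $z$ in cell $c$. For every job $j$ of type $z$, this fraction is at most $\sigma x_{jc}$. Charge it at the right endpoint of the cell. For a cell that is a single slot, this is the charge used in Program~\eqref{eq:LP}. The merged cell contributes at most $\sigma w_jf(u_{i-L})\le\sigma R_j$ for each job. Therefore
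$$\FRAC(I_i)\le\sigma\sum_{j\in J_i}(Z_j+R_j).$$

Since $I_i$ is a polytope scheduling instance, $\OPT(I_i)\le\rho(f)\,\FRAC(I_i)$. Lemma~\ref{lem:few} loses a factor $\theta^b$. The switch in Step 4 affects only jobs that are unfinished at time $u_i/\eps$, and these complete by $\theta u_i/\eps$, so it loses at most another factor $\theta^b$. Thus
\begin{equation}
\label{eq:hat}
\sum_zw_zf(\hat C_z)\le\theta^{2b}\sigma\rho(f)\sum_{j\in J_i}(Z_j+R_j).
\end{equation}

It remains to account for Step 5. If $s_i\le\eps\sigma\hat C_z$, then $s_i+\sigma\hat C_z\le\theta\sigma\hat C_z$. Otherwise, $s_i+\sigma\hat C_z\le2s_i/\eps=\kappa u_{i-L}$. In both cases, Lemma~\ref{lem:feasible} gives
$$w_jf(C_j)\le(\theta\sigma)^b\,w_jf(\hat C_z)+R_j.$$
Summing over $j\in J_i$ and applying Equation~\eqref{eq:hat} proves the lemma.
\end{proof}

\subsubsection{Choosing the Offset}
\begin{lemma}
\label{lem:offset}
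Some offset satisfies $R\le\eps Z$.
\end{lemma}
\begin{proof}
Choose the offset uniformly at random. For a fixed job $j$ in block $J_i$, the number $g=h_j-(i-L)$ is uniform in $\{1,\ldots,L\}$. By regularity and Equation~\eqref{eq:tail},
$$R_j\le\kappa^b\,w_jf(u_{i-L})\le\kappa^b\,\theta^{-ag}\,w_jf(u_{h_j})\le\frac{\kappa^b\,\theta^{-ag}}{\eps}\,Z_j.$$
The expectation of $\theta^{-ag}$ is at most $1/(L(\theta^a-1))$. By Equation~\eqref{eq:L}, the expectation of $R_j$ is then at most $\eps Z_j$. Summing over the jobs gives the claim.
\end{proof}

Take the offset from Lemma~\ref{lem:offset}, and sum Lemma~\ref{lem:block} over its blocks. By Lemma~\ref{lem:LP}, the output has cost at most
$$\Big(\theta^{3b+1}\sigma^{b+1}\rho(f)+\eps\Big)\,\theta^{2b}\cdot\OPT.$$
Since $\rho(f)\le b+1$, the factor is $\rho(f)+O(\eps)$. Rescaling $\eps$ completes the proof of Theorem~\ref{thm:alg}.

\section{Conclusion}
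For every regular cost function, the best ratio attainable in polynomial time for polytope scheduling is the integrality gap of the fractional relaxation, up to an arbitrarily small error and unless $\mathrm{P}=\mathrm{NP}$. For total weighted completion time, this ratio is $2$.

Our hard instances use a number of resources per job that grows as $\eps$ decreases. It is natural to ask for the threshold when this number is a given constant, starting with graph scheduling, where the jobs are edges of a graph. Our reduction also does not preserve special structure of the polytope. In particular, it leaves open the threshold for unrelated machines, and for the support-submodular polytopes of~\cite{JLZ}.

\end{document}
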